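\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{proposition}{Proposition}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}

\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\src}{\mathsf{s}}
\newcommand{\snk}{\mathsf{t}}

\title{On average over arbitrarily few twists, $100\%$ of odd-degree hyperelliptic curves of genus $g$ have no unexpected points of degree at most $g-2$}
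\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $f$ range over the monic integer polynomials of degree $2g+1$, ordered by height. For each fixed $g\geq 2$, it is conjectured that $100\%$ of the curves $y^2=f(x)$ have only one rational point. We prove this for every $g\geq 3$ after an additional average over the twists $dy^2=f(x)$ with $d\leq D$, where $D$ may tend to infinity arbitrarily slowly with the height. More generally, $100\%$ of these curves have no unexpected points of degree at most $g-2$; in particular, they have no unexpected quadratic points when $g\geq 4$. The main ingredient is a way of controlling $2^k$-Selmer groups, for all $k$, using only information modulo $2$.
\end{abstract}

\section{Introduction}

Fix $g\geq 1$ and put $n=2g+1$. Let
\[
\cF_g=\{f(x)=x^n+a_1x^{n-1}+\dots+a_n \mid a_i\in\Z,\ \disc(f)\neq 0\},
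\]
and let $\cF_{g,X}$ be the subset on which the height $\max|a_i|^{1/i}$ is less than $X$. Bhargava--Gross \cite{BG13} and Poonen--Stoll \cite{PS14} conjectured that for each $g\geq 2$, the point at infinity $P_\infty$ is the only rational point on $100\%$ of the curves $y^2=f(x)$. Poonen and Stoll proved this for a proportion of curves that is positive when $g\geq 3$ and tends to $1$ as $g\to\infty$. Laga and Swaminathan \cite{LS24} proved that when $g\geq 4$, a proportion of at least $2^{-4g^2-6g-7}$ also have no quadratic points other than those with rational $x$-coordinate.

Both results rest on the equidistribution of $2$-Selmer elements in $\F_2^g$. This space is finite, so for fixed $g$ the method leaves a positive proportion of curves undecided. To reach $100\%$ along these lines, one has to understand $2^k$-Selmer groups for every $k$, and no orbit parametrization is known that would allow them to be counted.

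In this paper we show that a very small amount of twisting removes this obstacle. For $d\geq 1$, let $C_{f,d}$ be the smooth projective curve with affine equation $dy^2=f(x)$, and let $J_{f,d}$ be its Jacobian. This is the curve attached to $d^nf(x/d)\in\cF_g$, so each value of $d$ gives a subfamily of $\cF_g$ defined by congruence conditions.

\subsection{Results}

We say that a property of pairs $(f,d)$ holds for \emph{$100\%$ of pairs} if
\begin{equation}\label{eq-density}
\lim_{D\to\infty}\ \liminf_{X\to\infty}\ \frac{\#\{(f,d)\in\cF_{g,X}\times\{1,\dots,D\} \text{ with the property}\}}{D\cdot\#\cF_{g,X}}=1.
\end{equation}
Note the order of the limits: $D$ stays fixed while the height tends to infinity. By a diagonal argument, \eqref{eq-density} implies that the proportion tends to $1$ whenever $D=D(X)$ tends to infinity slowly enough.

A point $P\in C_{f,d}(\overline{\Q})$ is \emph{expected} if $P=P_\infty$ or $\Q(x(P))\neq\Q(P)$, and \emph{unexpected} otherwise. In degrees $1$ and $2$ this is the definition of \cite{LS24}.

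\begin{theorem}\label{thm-main}
Let $g\geq 3$. For $100\%$ of pairs $(f,d)$, the curve $C_{f,d}$ has no unexpected point of degree at most $g-2$. In particular, $100\%$ of these curves have exactly one rational point, and if $g\geq 4$ then $100\%$ have no unexpected quadratic point.
\end{theorem}

The same proof bounds ranks. For an abelian variety $J/\Q$, write $\fS(J)=\varprojlim_k\Sel_{2^k}J$. This $\Z_2$-module contains $J(\Q)\otimes\Z_2$.

\begin{theorem}\label{thm-rank}
Let $g\geq 1$. For $100\%$ of pairs $(f,d)$, the module $\fS(J_{f,d})$ has rank at most $1$, and hence so does $J_{f,d}(\Q)$.
\end{theorem}

Both theorems follow from a statement about the position of Selmer elements at $2$. Integrating the differentials $x^i\,dx/y$ for $0\leq i<g$ gives a homomorphism $\log\colon J_{f,d}(\Q_2)\to\Q_2^g$ with finite kernel, and hence a map $\log\colon\fS(J_{f,d})\to\Q_2^g$. Let $\cF_g(\Z_2)$ be the space of monic separable polynomials of degree $n$ over $\Z_2$, and let $\P\colon\Q_2^g\smallsetminus\{0\}\to\P^{g-1}(\Q_2)$ be the natural map.

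\begin{theorem}\label{thm-null}
Let $g\geq 1$, and let $\cZ\subset\cF_g(\Z_2)\times\P^{g-1}(\Q_2)$ be a closed set of measure zero. For $100\%$ of pairs $(f,d)$, every nonzero $c\in\fS(J_{f,d})$ satisfies $\log c\neq 0$ and $(f,\P\log c)\notin\cZ$.
\end{theorem}

We do not prove the original conjecture, which is the case $D=1$. We also do not treat points of degree $g-1$, such as rational points in genus $2$, because the dimension count in Lemma~\ref{lem-null} fails for them. The rate of convergence in $D$ given by the proof is extremely slow.

\subsection{Methods}

We study the twists in cubes $\{d_x\mid x\in\{0,1\}^N\}$, where each coordinate of $x$ chooses between two primes. There are four steps.
\begin{enumerate}
\item We deduce Theorems~\ref{thm-main} and~\ref{thm-rank} from Theorem~\ref{thm-null} by Selmer group Chabauty; see \S\ref{sec-chab}.
\item We show that the modules $\fS(J_{f,d_x})$ in a cube are governed by a single system of linear equations over the ring $\Z_2[(-1)^{x_1},\dots,(-1)^{x_N}]$; see Proposition~\ref{prop-lift}. Its reduction to $\F_2$ describes the $2$-Selmer groups. We know nothing else about its coefficients.
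\item We show that the reduction is random. The Chebotarev density theorem is of no use here, because the primes are fixed while the fields grow. We prove a substitute by the geometry of numbers; see Propositions~\ref{prop-cheb} and~\ref{prop-random}.
\item We show that if the reduction is random, then the solutions of \emph{every} lift are spread out $2$-adically as $x$ varies; see Proposition~\ref{prop-lag}. This is the main new idea. Using Ramsey theory, we cut the cube into pieces on which the solution depends only on the number $r$ of blocks of primes that have been exchanged. For a suitably designed block, the dependence on $r$ is a $2$-adic isometry; see \S\ref{sec-walk}.
\end{enumerate}
These steps are assembled in \S\ref{sec-proof}.

\subsection{Previous work}

Selmer group Chabauty goes back to McCallum \cite{McC94}. It was developed in \cite{PS14} and extended to subvarieties of abelian varieties in \cite{LS24}. Gunther and Morrow \cite{GM19} obtained conditional bounds for points of small degree on a positive proportion of curves in $\cF_g$. For a \emph{fixed} hyperelliptic curve, it is known that almost all quadratic twists have no rational points besides Weierstrass points; see \cite{Qua26}.

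Smith \cite{Smi26} determined the distribution of $2^\infty$-Selmer groups among the quadratic twists of a fixed abelian variety, under hypotheses on its $2$-torsion. The use of grids of twists is taken from his work. His source of randomness at level $2^k$ is the Chebotarev density theorem in governing fields, which requires the twist to be large in terms of the variety. It therefore does not apply in the regime \eqref{eq-density}.

We describe $2$-Selmer groups by Lagrangian subspaces, following Poonen and Rains \cite{PR12}. We reveal them one prime at a time, following Swinnerton-Dyer \cite{SD08} and Klagsbrun, Mazur, and Rubin \cite{KMR14}. The count in \S\ref{sec-cheb} is a rough form of the count in \cite{BG13}, extended to quadratic spaces that need not be split. The use of Ramsey's theorem to make a polynomial symmetric on subcubes is due to Alon and Beigel \cite{AB01}.

\section{Selmer group Chabauty at infinite level}\label{sec-chab}

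In this section, we deduce the first two theorems from the third.

\begin{lemma}\label{lem-null}
Let $g\geq 3$. Consider the points $(f,\P\log[E-(g-2)P_\infty])$, where $f\in\cF_g(\Z_2)$, $d\in\Q_2^\times$, and $E\in(\Sym^{g-2}C_{f,d})(\Q_2)$ is such that the logarithm is nonzero. The closure $\cZ$ of this set has measure zero.
\end{lemma}
\begin{proof}
Multiplying $d$ by a square only rescales the logarithm. So we may fix $d$, one of eight representatives, and restrict $f$ to a ball. The pairs $(f,E)$ then form a compact analytic manifold of dimension $n+g-2$, on which the logarithm is analytic. The set in question is therefore subanalytic of dimension at most $n+g-2$. By \cite[\S3]{DD88}, the closure of a subanalytic set is subanalytic of the same dimension. The ambient space has dimension $n+g-1$, so the closure has measure zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}, assuming Theorem~\ref{thm-null}]
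We first check that $J_{f,d}(\Q)$ is torsion-free for $100\%$ of pairs. There is no $2$-torsion when $f$ is irreducible. Suppose that an odd prime $p$ exactly divides $d$ and does not divide $\disc(f)$. Then an element of inertia at $p$ acts as $-1$ on $J_{f,d}[\ell]$ for every odd prime $\ell\neq p$. Two such primes therefore rule out odd torsion, and they exist for $100\%$ of pairs because $\sum 1/p$ diverges.

Let $P$ be an unexpected point of degree $e\leq g-2$, and let $E$ be the sum of its conjugates. These have distinct $x$-coordinates. A function with divisor $E-eP_\infty$ would be a polynomial in $x$, whose zeros would form whole fibers of $x$. So the class $[E-eP_\infty]\in J_{f,d}(\Q)$ is nonzero. If there is no torsion, it gives a nonzero $c\in\fS(J_{f,d})$ with $(f,\P\log c)$ in the set $\cZ$ of Lemma~\ref{lem-null}. Theorem~\ref{thm-null} excludes this for $100\%$ of pairs.
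\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-rank}, assuming Theorem~\ref{thm-null}]
If the rank is at least $2$, then the first coordinate of $\log c$ vanishes for some nonzero $c$. Take $\cZ$ to be the locus where the first coordinate vanishes, which is empty if $g=1$.
\end{proof}

\section{Equidistribution of sums over walks}\label{sec-walk}

This section is purely combinatorial. Its goal is Proposition~\ref{prop-walk}.

Let $I$ be a finite set. Every function $\{0,1\}^I\to\Z_2$ can be written uniquely as $\sum_{S\subset I}a_Sx^S$, where $x^S=\prod_{i\in S}x_i$. Let $R_I$ be the $\Z_2$-algebra generated by the functions $(-1)^{x_i}=1-2x_i$. It consists of the functions with $2^{\#S}\mid a_S$ for all $S$. Each element of $R_I$ is constant modulo $2$, and we call it \emph{odd} or \emph{even} accordingly. The ring $R_I$ is local with residue field $\F_2$, and it is stable under the substitutions $x_i\mapsto 1-x_i$.

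A \emph{layered graph} is a finite set $H=H_1\sqcup H_2\sqcup H_3$, with a linear order on each layer $H_i$ and a set of directed edges, each going from $H_1$ to $H_2$ or from $H_2$ to $H_3$. Isomorphisms must preserve the layers, orders, and edges. Subgraphs are always induced. We write $mH$ for the disjoint union of $m$ copies of $H$, placed one after another in the order of each layer.

\begin{definition}\label{def-network}
The \emph{nodes} of a layered graph $H$ are a source $\src$, a sink $\snk$, and two \emph{inner nodes} $v,v^*$ for each $v\in H$. A \emph{network} on $H$ assigns a weight $L(u,w)\in R_H$ to every pair of nodes with $u\neq\snk$ and $w\neq\src$. The weight $L(\src,\snk)$ is arbitrary. Among the others, the odd weights must be exactly
\[
L(\src,v)\ \ (v\in H_1),\qquad L(v,\snk)\ \ (v\in H_3),\qquad L(u,w)\text{ and }L(w^*,u^*)\ \ (u\to w\text{ an edge}).
\]
\end{definition}

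Put $x_{v^*}=x_v$. The \emph{walk sums} of a network are the functions on $\{0,1\}^H$ given by
\begin{equation}\label{eq-walk}
G(u,w)=\sum_{j\geq 0}\ \sum_{v_1,\dots,v_j\text{ inner}}L(u,v_1)\,x_{v_1}\,L(v_1,v_2)\cdots x_{v_j}\,L(v_j,w).
\end{equation}
A walk with $e$ even steps has $j\leq 3e+3$. The product of its weights is an element of $R_H$ whose coefficients are divisible by $2^e$. Hence \eqref{eq-walk} converges, and a term whose coefficient has valuation $\nu$ has degree at most $(3\nu+3)+\nu$. In other words,
\begin{equation}\label{eq-val}
\text{the coefficient of $x^S$ in $G(u,w)$ has valuation at least }(\#S-3)/4.
\end{equation}

\begin{proposition}\label{prop-walk}
For all $k\geq 2$ and $\gamma>0$, there is a layered graph $H$ with the following property. For every network on $H$ and every nontrivial character $\psi$ of $\Z/2^k\Z$, the average of $\psi(G(\src,\snk))$ over $\{0,1\}^H$ has absolute value at most $\gamma$.
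\end{proposition}

Fix $k\geq 2$ for the rest of the section.

\subsection{Reduction to homogeneous networks}

We need the following Ramsey theorem. \emph{Given a layered graph $B$ and integers $j,r$, there is a layered graph $B'$ such that, whenever the subsets of $B'$ of size at most $j$ are colored with $r$ colors, there is a copy of $B$ in $B'$ in which isomorphic subsets have the same color.} Ne\v{s}et\v{r}il--R\"odl \cite{NR77} and Abramson--Harrington \cite{AH78} proved this for finite ordered relational structures. To deduce it for layered graphs, order the layers consecutively and record them by unary relations. Then delete from the resulting structure the vertices and edges not allowed in a layered graph. This destroys no copy of $B$.

Given nodes $u,w$ and a subset $S\subset H$, the \emph{type} of $(u,w,S)$ is the isomorphism class of the subgraph on the vertices involved, with $u,w,S$ marked on it. A network is \emph{homogeneous in degree $j$} if, for $\#S=j$, the coefficient of $x^S$ in $G(u,w)$ modulo $2^k$ depends only on the type of $(u,w,S)$. It is \emph{homogeneous} if this holds for all $j$.

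Networks can be restricted to certain faces of the cube. Let $B\subset H$ be a subgraph. Fix the variables outside $B$ so that no variable fixed at $1$ lies in a connected component that meets $B$. For nodes $u,w$ of $B$, let $L'(u,w)$ be the part of \eqref{eq-walk} in which all the $v_i$ lie outside $B$. Then $L'$ is a network on $B$, because each new walk that begins or ends over $B$ has an even step. Its walk sums are the restrictions of those of $L$.

\begin{lemma}\label{lem-homog}
For every layered graph $B$ and every $\gamma>0$, there is a layered graph $H$ with the following property. For every network on $H$, all but a fraction $\gamma$ of $\{0,1\}^H$ is a disjoint union of faces, on each of which the network restricts to a homogeneous network on a copy of $B$.
\end{lemma}
\begin{proof}
By \eqref{eq-val}, every network is homogeneous in degrees at least $4k$. It is therefore enough to prove, and apply $4k$ times, the version of the lemma in which the given network is homogeneous in degrees $>j$ and the restrictions are to be homogeneous in degrees $\geq j$.

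Color each set of at most $j+2$ vertices by the list of coefficients modulo $2^k$ attached to the triples $(u,w,S)$ with $\#S=j$ that involve exactly these vertices. Let $B'$ be given by the Ramsey theorem for such colorings, and let $H=mB'$. In the $i$-th summand, choose a copy $B_i$ of $B$ on which the color depends only on the isomorphism class.

Now fix the variables outside $\bigcup B_i$. Outside a fraction $(1-2^{-\#B'})^m$ of the cases, there is a summand in which all the fixed variables are $0$. This fraction is at most $\gamma$ for large $m$. Take the first such summand, say the $i$-th, and fix the variables of the other $B_{i'}$ arbitrarily. The network restricts to $B_i$.

Let $T$ be the set of variables fixed at $1$. The new coefficient attached to $(u,w,S)$ is the sum over $T'\subset T$ of the old coefficients attached to $(u,w,S\cup T')$. Since $T$ lies in the other summands, the type of $(u,w,S\cup T')$ is determined by $T'$ and the type of $(u,w,S)$. If $\#S\geq j$, each term of the sum is thus determined by the type of $(u,w,S)$, either by the choice of $B_i$ or by hypothesis.
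\end{proof}

\subsection{A block that acts as an isometry}

Let $\Pi$ be a layered graph with $2^{k+1}$ vertices in each layer and the following edges. Those from $\Pi_1$ to $\Pi_2$ form a matching of size $2^k$, and so do those from $\Pi_2$ to $\Pi_3$. The two matchings share exactly one vertex. Thus $\Pi$ contains a unique directed path of length $2$, which runs from a vertex $b\in\Pi_1$ to a vertex $c\in\Pi_3$. A direct count shows that
\begin{equation}\label{eq-small}
\text{each isomorphism class of subsets of size $1$ or $2$ occurs in $\Pi$ a multiple of $2^k$ times.}
\end{equation}

\begin{lemma}\label{lem-isom}
Let $m\geq 2$ and consider a homogeneous network on $m\Pi$. Give all the variables in the $i$-th copy of $\Pi$ a common value $z_i\in\{0,1\}$. Then there is a permutation $\Phi$ of $\Z/2^k\Z$ such that $G(\src,\snk)\equiv\Phi(z_1+\dots+z_m)\pmod{2^k}$.
\end{lemma}
\begin{proof}
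Call the copies of $\Pi$ \emph{blocks}. By homogeneity, the coefficient of a monomial in the $z_i$ depends, modulo $2^k$, only on its degree. So there are $a_j\in\Z_2$ with
\[
G(\src,\snk)\equiv\Phi(r):=\sum_{j=0}^m a_j\binom{r}{j}\pmod{2^k},\qquad r=z_1+\dots+z_m.
\]
We claim that they can be chosen so that
\begin{equation}\label{eq-mahler}
a_1\text{ is odd},\qquad \ord_2a_j>\lfloor\log_2j\rfloor\quad(j\geq 2).
\end{equation}
This suffices, by a standard argument (cf.\ \cite{Ana94}). Indeed,
\[
\binom{r+h}{j}-\binom{r}{j}=\sum_{i=1}^{j}\frac{h}{i}\binom{h-1}{i-1}\binom{r}{j-i}
\]
has valuation at least $\ord_2h-\lfloor\log_2j\rfloor$, so \eqref{eq-mahler} gives $\ord_2(\Phi(r+h)-\Phi(r))=\ord_2h$.

\medskip
\noindent\emph{The case $j=1$.} Modulo $2$, only walks whose steps are all odd contribute. Exactly one of these passes through each block, and it meets no other block. So $a_1$ is odd.

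\medskip
\noindent\emph{The case $j\geq 3$.} Modulo $2^k$, the number $a_j$ is the sum of the coefficients of the $x^S$ for which $S$ meets exactly the first $j$ blocks. The type of $S$ is determined by the types of its intersections with the blocks. Applying \eqref{eq-small} to one block at a time, we may discard all $S$ that meet some block in only one or two vertices. The remaining $S$ have at least $3j$ elements. By \eqref{eq-val}, we may take $\ord_2a_j\geq(3j-3)/4>\lfloor\log_2j\rfloor$.

\medskip
\noindent\emph{The case $j=2$.} We must show that $4\mid a_2$. Inverting \eqref{eq-walk} expresses $L(u,w)$ by the same formula, with $G$ in place of $L$ and a sign $(-1)^j$. In that formula, the coefficient of $x^S$ involves only $u$, $w$, and the nodes over $S$. So the weights are homogeneous too, and
\[
L(u,w)\equiv\beta(u,w)+2\sum_l\mu(u,w,l)\,x_l\pmod 4,
\]
where $\beta\in\Z/4\Z$ and $\mu\in\Z/2\Z$ depend only on the types of their arguments.

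Set $z_i=0$ for $i>2$. If neither $u$ nor $w$ lies over block $i$, then $L(u,w)$ is independent of $z_i$ modulo $4$, because each layer of $\Pi$ has even size. So only walks that meet both blocks contribute to the coefficient $a_2$ of $z_1z_2$. Such a walk has an even step from one block to the other, and modulo $4$ we may assume that all its other steps are odd.

Let $U\subset\Pi$ be the set of vertices that can be reached from $\src$ by odd steps, and let $V\subset\Pi$ be the set of those from which $\snk$ can be reached by odd steps. In both cases the path is unique. Use superscripts to indicate blocks. We obtain
\[
a_2\equiv\Gamma_{12}+\Gamma_{21}\pmod 4,\qquad \Gamma_{ii'}=\sum_{u\in U^i}\ \sum_{w\in V^{i'}}\Big(\beta(u,w)+2\sum_{l\in\Pi^i\cup\Pi^{i'}}\mu(u,w,l)\Big),
\]
where every $\beta(u,w)$ is even. The set $U$ has an even number of vertices in each of the first two layers, and $U\cap\Pi_3=\{c\}$. Likewise $V$ has an even number in each of the last two layers, and $V\cap\Pi_1=\{b\}$. A term in which $u$ is the only argument from its block depends on $u$ only through its layer, and similarly for $w$. Hence
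\begin{equation}\label{eq-gamma}
\Gamma_{ii'}\equiv\beta(c^i,b^{i'})+2\sum_{(w,l)\in V\times\Pi}\mu(c^i,w^{i'},l^{i'})+2\sum_{(u,l)\in U\times\Pi}\mu(u^i,b^{i'},l^i)\pmod 4.
\end{equation}

A type can detect which block comes first only if it involves vertices of both blocks in the same layer. In the first sum, this happens only if $w$ or $l$ lies in $\Pi_3$. Each type of such a pair $(w,l)$ occurs an even number of times:
\begin{itemize}
\item if $w\in\Pi_3$, this follows from \eqref{eq-small}, since $\Pi_3\subset V$;
\item if $w\in\Pi_2$, there are $2^k$ adjacent pairs and $2^k(2^{k+1}-1)$ nonadjacent pairs;
\item if $w=b$, there are $2^{k+1}$ pairs.
\end{itemize}
So these terms cancel. The same argument applies to the second sum, with the layers reversed. The remaining terms of \eqref{eq-gamma} are unchanged when $i$ and $i'$ are exchanged. Thus $\Gamma_{12}\equiv\Gamma_{21}\pmod 4$. Both are even, so $4\mid a_2$.
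\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-walk}]
Choose $m$ so large that a sum of $m$ random bits is within $\gamma/6$ of uniform modulo $2^k$, in total variation. Then choose $m'$ so large that, for all but a fraction $\gamma/3$ of the points of the cube on $B=m'(m\Pi)$, some summand $m\Pi$ has constant variables on each of its blocks. Apply Lemma~\ref{lem-homog} to $B$ and $\gamma/3$.

On each resulting face, sort the points by the first such summand and by the values of the variables outside it. The restriction of the network to that summand is homogeneous, as in the last paragraph of the proof of Lemma~\ref{lem-homog}. On each part, $(z_1,\dots,z_m)$ is uniformly distributed. By Lemma~\ref{lem-isom}, the average of $\psi(G(\src,\snk))$ on each part has absolute value at most $\gamma/3$.
\end{proof}

\section{Lifts of a random Lagrangian subspace}\label{sec-lag}

In this section, we set up a linear-algebraic model for a cube of twists and prove the analogue of Theorem~\ref{thm-null} for it.

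Let $Q=\{1,\dots,N\}\times\{0,1\}$. Consider the space $\bigoplus_{q\in Q}\F_2^2$, with coordinates $u_q,t_q$ and quadratic form $\sum u_qt_q$. A \emph{Lagrangian} is a subspace of dimension $2N$ on which this form vanishes. For $Y\subset Q$, put
\[
(a^Y_q,b^Y_q)=(u_q,t_q)\ \text{ if }q\in Y,\qquad (a^Y_q,b^Y_q)=(t_q,u_q)\ \text{ if }q\notin Y.
\]
A Lagrangian $\cL$ is \emph{transverse to $Y$} if $b^Y\colon\cL\to\F_2^Q$ is an isomorphism. We use the following standard facts.
\begin{itemize}
\item The Lagrangians transverse to $Y$ are the graphs $a^Y=Kb^Y$ of alternating matrices $K$. They make up more than one fifth of all $\prod_{i=0}^{2N-1}(2^i+1)$ Lagrangians.
\item A nonzero vector lies in a uniformly random Lagrangian with probability less than $2^{1-2N}$.
\item Every Lagrangian is transverse to some $Y$.
\end{itemize}

A \emph{marked Lagrangian} is a Lagrangian $\cL$ together with a linear map $\lambda\colon\cL\to\F_2^g$. Let $R=R_{\{1,\dots,N\}}$. A \emph{lift} of $(\cL,\lambda)$ is a free $R$-module $\bL$ of rank $2N$, with $R$-linear maps $u_q,t_q\colon\bL\to R$ and $\lambda\colon\bL\to R^g$ whose reductions identify $\bL\otimes_R\F_2$ with $(\cL,\lambda)$.

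For $x\in\{0,1\}^N$, evaluation at $x$ turns $\bL$ into a free $\Z_2$-module $\bL_x$. Put
\[
Y(x)=\{(i,x_i)\mid 1\leq i\leq N\},\qquad \bS_x=\{z\in\bL_x\mid b^{Y(x)}(z)=0\}.
\]
We say that $x$ \emph{hits} a set $Z\subset\Z_2^g$ if $\lambda(z)\in Z$ for some $z\in\bS_x\smallsetminus 2\bS_x$.

\begin{proposition}\label{prop-lag}
For every $\epsilon>0$ there is an $\eta>0$ such that, for every $k\geq 2$ and all sufficiently large $N$,
\[
\E_{(\cL,\lambda)}\ \sup_{\bL,\,Z}\ \Pr_x[\,x\text{ hits }Z\,]\leq\epsilon.
\]
Here $(\cL,\lambda)$ and $x$ are uniformly distributed, $\bL$ runs over all lifts of $(\cL,\lambda)$, and $Z$ runs over the $\Z_2^\times$-stable unions of residue classes modulo $2^k$ that have measure at most $\eta$.
\end{proposition}
\begin{proof}
\noindent\emph{Step 1: reduction to character sums.} Choose $s$ with $2^{1-2s}\leq\epsilon/3$, and then $\eta$ with $2s\cdot4^s\eta\leq\epsilon/3$. Let $Q'=\{1,\dots,s\}\times\{0,1\}$.

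For fixed $x$, consider the vectors of $\cL$ with $b^{Y(x)}_q=0$ for all $q\notin Q'$. Outside an event of probability $2^{2N-2s}\cdot2^{1-2N}\leq\epsilon/3$, they project injectively to $\bigoplus_{Q'}\F_2^2$. Their image is then a Lagrangian, so it is transverse to some $Y'\subset Q'$. Hence $\cL$ is transverse to $Y'(x):=Y'\cup(Y(x)\smallsetminus Q')$.

From now on, fix $x_1,\dots,x_s$ and one of the $4^s$ sets $Y'$. Let $\Omega$ be the set of $x$ for which $\cL$ is transverse to $Y'(x)$, and write $a,b$ for the coordinates attached to $Y'(x)$. Let $Q''\subset Q'$ be the symmetric difference of $Y'(x)$ and $Y(x)$.

For $x\in\Omega$, the map $b\colon\bL_x\to\Z_2^Q$ is an isomorphism. An element $z$ lies in $\bS_x$ exactly when $h=b(z)$ is supported on $Q''$ and $a_q(z)=0$ for $q\in Q''$. If $z\notin2\bS_x$, we can scale it by a unit so that $h_{q_0}=1$ for some $q_0\in Q''$. Fix $q_0$, for which there are at most $2s$ choices. Put $r=\#Q''-1$ and
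\[
\Psi(z)=\big((a_q(z))_{q\in Q''\smallsetminus\{q_0\}},\ \lambda(z)\big)\in\Z_2^{r+g}.
\]
If $x$ hits $Z$ by way of $q_0$, then $\Psi(b^{-1}h)\in 2^k\Z_2^r\times Z$ for one of $2^{kr}$ representatives $h$ modulo $2^k$.

Expand this condition in characters. The trivial character contributes at most $2^{-kr}\eta$ for each $h$, hence at most $2s\cdot4^s\eta$ in total. Every other character has the form $\psi\circ\ell$, where $\ell\colon\Z_2^{r+g}\to\Z_2$ is a surjective linear map and $\psi$ is a nontrivial character of $\Z/2^k\Z$. The number of terms is bounded independently of $N$. So it is enough to fix $h,\ell,\psi$, put $F(x)=\ell\Psi(b^{-1}h)$ for $x\in\Omega$, and prove that
\begin{equation}\label{eq-charsum}
\E_{(\cL,\lambda)}\ \sup_{\bL}\ \big|\E_x\,1_\Omega(x)\,\psi(F(x))\big|\longrightarrow 0\qquad(N\to\infty).
\end{equation}

\medskip
\noindent\emph{Step 2: the data modulo $2$.} Let $x\in\Omega$, and write $\cL$ as the graph $a=Kb$. For $q\notin Q'$, with standard basis vector $e_q$, define elements of $\F_2$ by
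\[
\alpha_q=a_q(b^{-1}h),\qquad \omega_q=\ell\Psi(b^{-1}e_q).
\]
Fix $x$ and condition on $x\in\Omega$. Then $K$ and the matrix of $\lambda\circ b^{-1}$ are uniform and independent. The bit $\alpha_q$ is a linear form in the entries $K_{qq'}$ with $q'\in Q''$, and it involves $K_{qq_0}$. The bit $\omega_q$ is a nonzero linear form in $\lambda(b^{-1}e_q)$ and the entries $K_{qq'}$ with $q'\in Q''\smallsetminus\{q_0\}$. Hence the bits $\alpha_q$ and $\omega_q$ for $q\notin Q'$, and the bits $K_{qq'}$ for unordered pairs of distinct $q,q'\notin Q'$, are uniform and independent.

Let $I\subset\{s+1,\dots,N\}$ and $\tilde I=I\times\{0,1\}$. The \emph{$I$-data} at $x$ are the bits $\alpha_q,\omega_q,K_{qq'}$ with $q,q'\in\tilde I$. The \emph{$I$-face} through $x$ is obtained by varying the coordinates in $I$. Moving in this face only exchanges some $a_q$ with $b_q$ for $q\in\tilde I$. So the $I$-data at $x$ determine which points of the face lie in $\Omega$, and they determine the $I$-data at those points.

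\medskip
\noindent\emph{Step 3: good faces.} Let $\gamma>0$, and let $H$ be given by Proposition~\ref{prop-walk}. Suppose that $I$ is identified with $H$. Identify $\tilde I$ with the inner nodes by $v=(v,0)$ and $v^*=(v,1)$, and put $v^{**}=v$. Call an $I$-face \emph{good} if it contains a point of $\Omega$ at which the nonzero $I$-data are exactly
\[
K_{vv^*}\ \ (v\in H),\qquad K_{uw^*}\ \ (u\to w\text{ an edge}),\qquad\alpha_{v^*}\ \ (v\in H_1),\qquad\omega_v\ \ (v\in H_3),
\]
together with the transposed entries of $K$. We claim that a good face lies in $\Omega$, and that for every lift the average of $\psi(F)$ over it has absolute value at most $\gamma$.

Take the given point as the origin of the face, and keep the coordinates $a,b$ attached to it. Restrict $\bL$ to the face, so that it becomes a module over $R_H$ on which $b$ is an isomorphism. Consider the elements $z$ for which $b(z)$ agrees with $h$ outside $\tilde I$. For these we have
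\[
a_w=\tilde\alpha_w+\sum_{u\in\tilde I}\tilde K_{wu}b_u\quad(w\in\tilde I),\qquad \ell\Psi=F_0+\sum_{u\in\tilde I}\tilde\omega_ub_u,
\]
where all coefficients lie in $R_H$, and $\tilde\alpha,\tilde K,\tilde\omega$ lift $\alpha,K,\omega$.

At the point $(x_v)$ of the face, the element that defines $F$ must satisfy $b_v=b_{v^*}=0$ if $x_v=0$, and $a_v=a_{v^*}=0$ if $x_v=1$. Equivalently, $b_w=x_w(b_w+a_{w^*})$ for all $w\in\tilde I$. Put
\[
L(u,w)=1_{u=w}+\tilde K_{w^*u},\qquad L(\src,w)=\tilde\alpha_{w^*},\qquad L(u,\snk)=\tilde\omega_u,\qquad L(\src,\snk)=F_0.
\]
By the choice of the $I$-data, $L$ is a network on $H$. The equations become
\[
b_w=x_w\Big(L(\src,w)+\sum_{u\in\tilde I}b_uL(u,w)\Big).
\]
The odd steps form no cycle, so this system is invertible and is solved by iteration. Therefore the face lies in $\Omega$, and $F=G(\src,\snk)$ on it. The claim now follows from Proposition~\ref{prop-walk}.

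\medskip
\noindent\emph{Step 4: good faces cover $\Omega$ evenly.} Choose disjoint sets $I_1,\dots,I_M\subset\{s+1,\dots,N\}$, each identified with $H$, where $M\to\infty$ as $N\to\infty$. Let $\nu(x)$ be the number of $j$ for which the $I_j$-face through $x$ is good. This number does not depend on the lift. By Step 2, conditionally on $x\in\Omega$, these $M$ events are independent and have a common probability $p>0$ that depends only on $H$. By Step 3, every lift satisfies
\[
\big|\E_x\,1_\Omega\,\psi(F)\big|\leq\E_x\,1_\Omega\Big|1-\frac{\nu}{pM}\Big|+\gamma\,\E_x\,1_\Omega\,\frac{\nu}{pM}.
\]
The mean of the right-hand side over $(\cL,\lambda)$ is at most $(pM)^{-1/2}+\gamma$. As $\gamma$ was arbitrary, \eqref{eq-charsum} follows.
\end{proof}

\section{A Chebotarev estimate at fixed primes}\label{sec-cheb}

The purpose of this section is to show that for most $f$, every cohomology class of small conductor is equidistributed on a given large set of primes.

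For $\kappa\geq2$, let $\cF_g^\kappa$ be the set of $f\in\cF_g$ with Galois group $S_n$ such that $m^2\mid\disc(f)$ implies $m\leq\kappa$. Bhargava, Shankar, and Wang \cite[Theorem 1.1 and \S4]{BSW22} proved that the density of $f$ with $p^2\nmid\disc(f)$ for all $p$ outside a finite set is the product of the local densities. Together with Hilbert irreducibility, this shows that the lower density of $\cF_g^\kappa$ tends to $1$ as $\kappa\to\infty$.

Let $f\in\cF_g^\kappa$, let $\theta$ be a root of $f$, and let $E=\Q(\theta)$. The Galois module $W=J_{f,d}[2]$ does not depend on $d$, and $\HH^1(\Q,W)$ is the group of classes of square norm in $E^\times/E^{\times2}$. We call a prime $p>\kappa$ \emph{special} if $f$ factors modulo $p$ as a linear polynomial times an irreducible one. For $\delta\in\HH^1(\Q,W)$, put $\varepsilon_p(\delta)=0$ unless $p$ is special and $\delta$ is unramified at $p$. In that case, put $\varepsilon_p(\delta)=1$ if $\delta$ is trivial at $p$, and $\varepsilon_p(\delta)=-1$ otherwise.

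\begin{proposition}\label{prop-cheb}
There are constants $c_1,c_2>0$, depending only on $g$ and $\kappa$, with the following property. Let $M\geq2$ and $r>0$, and let $P$ be a finite nonempty set of primes greater than $\kappa$. Consider the $f\in\cF_g^\kappa$ for which some nonzero $\delta\in\HH^1(\Q,W)$, unramified outside the divisors of some positive integer at most $M$, satisfies $|\sum_{p\in P}\varepsilon_p(\delta)|>r$. These $f$ have upper density at most $M^{c_1}\exp(-c_2r^2/\#P)$.
\end{proposition}
\begin{proof}
We write $\lesssim$ and $\approx$ for inequality and equality up to a factor $M^{O(1)}$. Let $f$ have height less than $X$, and let $\delta\in E^\times$ represent a class as in the statement.

\medskip
\noindent\emph{Step 1: pairs of symmetric matrices.} There is a fractional ideal $\mathfrak{a}$ of $\mathcal{O}_E$ such that $\delta\mathfrak{a}^2$ is integral and squarefree, and the norm of $\delta\mathfrak{a}^2$ is $\lesssim 1$. Let $\iota=[\mathcal{O}_E:\Z[\theta]]\leq\kappa$. Equip $\mathfrak{a}$ with the bilinear form and the Euclidean norm
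\[
\langle u,v\rangle=\iota^2\Tr\big(\delta uv/f'(\theta)\big),\qquad \|u\|^2=\iota^2\sum_{\sigma\colon E\to\mathbb{C}}\big|\sigma(\delta u^2/f'(\theta))\big|.
\]
The form is integral. The absolute value of its determinant is $\iota^{2n-2}N(\delta\mathfrak{a}^2)\approx1$, and this is also the square of the covolume. We have $|\langle u,v\rangle|\leq\|u\|\|v\|$ and $\|\theta u\|\leq2X\|u\|$.

By Minkowski's theory, $\mathfrak{a}$ has a basis $e_1,\dots,e_n$ with $\|e_i\|\leq1/w_i$, where $w_1\geq\dots\geq w_n$ are powers of $2$ and $\prod w_i\approx1$. The integer matrices $A=(\langle e_i,e_j\rangle)$ and $B=(\langle e_i,\theta e_j\rangle)$ satisfy
\begin{equation}\label{eq-box}
|A_{ij}|\leq 1/(w_iw_j),\qquad|B_{ij}|\leq2X/(w_iw_j).
\end{equation}
They determine $f$, which is the characteristic polynomial of $A^{-1}B$.

Since $A$ is nonsingular, $w_iw_{n+1-i}\leq1$ for all $i$. Hence $w_iw_{n+1-i}\approx1$ and $w_{g+1}\approx1$. We claim that moreover
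\begin{equation}\label{eq-cusp}
w_i/w_{i+1}\lesssim X\quad(1\leq i\leq g),\qquad w_g^2\leq2X.
\end{equation}
Let $V_i$ be the $\Q$-span of $e_1,\dots,e_i$. If $w_iw_{n-i}>2X$, then $V_i$ and $\theta V_i$ both equal $V_{n-i}^\perp$, which contradicts the irreducibility of $f$. This gives the first bound. If $w_g^2>2X$, then $V_g$ and $\theta V_g$ lie in $V_g^\perp$, and $V_g^\perp/V_g$ is a line. Imposing $g-1$ linear conditions in turn, we find $v\neq0$ with $v,\theta v,\dots,\theta^{g-1}v\in V_g$. Then $\Tr(\delta v^2\theta^j/f'(\theta))=0$ for $0\leq j\leq n-2$, so $\delta v^2\in\Q$. As $n$ is odd and $\delta$ has square norm, $\delta$ is a square, a contradiction.

\medskip
\noindent\emph{Step 2: the cusp.} Fix $(w_i)$. Adding to each $e_j$ a combination $\sum_{i<j}m_{ij}e_i$ with $|m_{ij}|\leq w_i/w_j$ gives at least $\prod_{i<j}w_i/w_j$ bases that satisfy \eqref{eq-box} up to a constant. They give distinct pairs $(A,B)$, since the only isometries commuting with $\theta$ are $\pm1$. The number of $f$ that give rise to $(w_i)$ is therefore
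\[
\ll\prod_{i\leq j}\max\Big(1,\frac1{w_iw_j}\Big)\max\Big(1,\frac X{w_iw_j}\Big)\prod_{i<j}\frac{w_j}{w_i}\ \approx\ X^{n(n+1)/2}\prod_{i=1}^g\rho_i,
\]
where we have used $w_{n+1-i}\approx1/w_i$, and where
\[
\rho_i=\max(1,w_i^2/X)\prod_{i<j\leq n-i}\min(X,w_iw_j)^{-1}.
\]
For $i<l\leq g$, the factors with $j=l$ and $j=n+1-l$ are each $\lesssim w_l/w_{l-1}$, by \eqref{eq-cusp}. The remaining factor has $j=g+1$. Using \eqref{eq-cusp} again, we get
\[
\rho_i\lesssim\max(1,w_i^2/X)\,(w_g/w_i)^2\min(X,w_i)^{-1}\lesssim\min(X,w_i)^{-1}.
\]
Since $w_1\lesssim X^g$, it follows that $\prod\rho_i\lesssim w_1^{-1/g}$. There are $\lesssim(\log w_1)^n$ tuples with a given $w_1\geq2$, and $\#\cF_{g,X}\asymp X^{n(n+1)/2}$. So for any $T\geq1$, the $f$ that give rise to some $w_1>T$ have upper density $\lesssim T^{-1/(2g)}$.

\medskip
\noindent\emph{Step 3: the main body.} If $w_1\leq T$, there are $(MT)^{O(1)}$ choices for $A$, and the entries of $B$ are bounded by $(MT)^{O(1)}X$. Fix $A$ and $p\in P$. If $p\mid\det A$, then $\delta$ is ramified at $p$ and $\varepsilon_p(\delta)=0$. Otherwise $\varepsilon_p(\delta)$ is a function of $B$ modulo $p$. Namely, it is $0$ unless $p$ is special, and then it is the Legendre symbol of $f'(a)\langle v,v\rangle$, where $v$ is an eigenvector of $A^{-1}B$ over $\F_p$ with eigenvalue $a$.

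This function has mean zero. Indeed, fix a polynomial $\bar f$ over $\F_p$ of the special shape. The isomorphism classes of pairs with characteristic polynomial $\bar f$ correspond to the four square classes of $(\F_p[x]/\bar f)^\times$, and the norm determines the isometry class of the first matrix. So the matrices $B$ form two orbits under $\mathrm{O}(A)(\F_p)$. These have opposite signs, and both have stabilizers of order $4$.

By the Chinese remainder theorem and Hoeffding's inequality, the $B$ with $|\sum_P\varepsilon_p|>r$ lie in a set of residue classes of density at most $2\exp(-r^2/(2\#P))$. The upper density we seek is thus
\[
\lesssim T^{-1/(2g)}+T^{O(1)}\exp(-r^2/(2\#P)).
\]
Take $T=\exp(cr^2/\#P)$ for a small constant $c>0$.
\end{proof}

\section{The Selmer groups of a cube of twists}\label{sec-cube}

We now show that a cube of twists fits the model of \S\ref{sec-lag}.

Fix $f\in\cF_g^\kappa$ and $d_0\geq1$. Let $S$ consist of $\infty$, the primes up to $\kappa$, and the primes dividing $d_0$. Put $\Delta_S=\prod_{v\in S}\Q_v^\times/\Q_v^{\times2}$. Let $q_{i,j}\notin S$ be distinct special primes, indexed by $(i,j)\in Q$, such that $q_{i,0}$ and $q_{i,1}$ have the same image in $\Delta_S$ for each $i$. We identify $Q$ with this set of primes. For $x\in\{0,1\}^N$, put
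\[
d_x=d_0\prod_{i=1}^Nq_{i,x_i},\qquad J_x=J_{f,d_x}.
\]
The $J_x$ are all isomorphic over $\Q_v$ for $v\in S$. Fix a basis of the lattice $\log J_x(\Q_2)$, and let $\lambda\colon J_x(\Q_2)\to\Z_2^g$ be the logarithm in this basis.

Define local conditions for $W$ as follows: the Kummer image of $J_x(\Q_v)$ if $v\in S$, and the unramified classes if $v\notin S$. For $Q'\subset Q$, let $\Sel^{Q'}\subset\HH^1(\Q,W)$ be the group of classes that satisfy these conditions outside $Q'$.

By \cite[\S4]{PR12}, the groups $\HH^1(\Q_v,W)$ carry quadratic forms that refine the Tate pairings, sum to zero on global classes, and make the Kummer images Lagrangian. These forms are the same for all quadratic twists \cite[Theorem 5.10]{Yu16}.

\subsection{Local computations}

Let $p\notin S$. Let $\tau$ generate the tame inertia group at $p$, and let $\phi$ be a Frobenius element with $\phi\tau\phi^{-1}=\tau^p$. Let $T$ be the $2$-adic Tate module of a twist $J_{f,d}$. We call a local cocycle with values in $T$ a \emph{Kummer cocycle} if its class comes from the $2$-adic completion of the group of local points.

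Suppose that $p\nmid d$. Then $(\tau-1)T$ is a direct summand of $T$. This is clear if $p\nmid\disc(f)$. Otherwise $p$ exactly divides $\disc(f)$, the reduction has one node, and $\tau$ acts by a transvection, which is nontrivial modulo $2$ because it exchanges two roots of $f$. The $2$-adic completion of $J_{f,d}(\Q_p)$ is finite, so every Kummer cocycle $c$ satisfies
\begin{equation}\label{eq-unram}
c(\tau)\in(\tau-1)T.
\end{equation}
Hence the Kummer image in $\HH^1(\Q_p,W)$ is contained in the unramified subgroup. The two are equal, since both have order $\#\HH^0(\Q_p,W)$. In particular, all our local conditions are Lagrangian.

Now let $p=q$ be special, so that $W\cong\F_2[\phi]/(\phi^{2g}-1)$ and $\HH^1(\Q_q,W)$ has dimension $2$. Choose linear maps $\ell,\ell'\colon T\to\Z_2$ such that, modulo $2$, the map $\ell$ is nonzero on $W^\phi$, while $\ell'(1-\phi^2)=0$ and $\ell'(1+\phi)\neq0$. For a cocycle $c$, define
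\begin{equation}\label{eq-ut}
u_q(c)=\ell(c(\tau)),\qquad t_q(c)=\ell'(c(\phi^2))-\tfrac12\ell'(1-\phi^2)\,c(\tau).
\end{equation}
These formulas have integral coefficients, and they do not depend on the twist because the action of $\phi^2$ does not. If $q\nmid d$, then $u_q$ vanishes on Kummer cocycles by \eqref{eq-unram}. If $q$ exactly divides $d$, then $\tau$ acts as $-1$. The relation $\phi^2\tau=\tau^{q^2}\phi^2$ then gives $2c(\phi^2)=(1-\phi^2)c(\tau)$, so $t_q$ vanishes on all cocycles.

Modulo $2$, both functionals vanish on coboundaries. The kernel of $u_q$ is the unramified line, and $t_q$ is nonzero on that line. So $u_q,t_q$ are coordinates on $\HH^1(\Q_q,W)$. Both axes are Kummer images, so the quadratic form is $u_qt_q$.

\subsection{The lift}

Suppose that $\Sel^\varnothing$ injects into $\bigoplus_{q\in Q}\HH^1(\Q_q,W)$. By Poitou--Tate duality and the reciprocity law for the quadratic forms, localization then identifies $\cL=\Sel^Q$ with a Lagrangian. It is marked by the reduction of $\lambda$, applied to the localization at $2$.

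\begin{proposition}\label{prop-lift}
There is a lift $\bL$ of $(\cL,\lambda)$ and, for each $x$, an injective homomorphism $\fS(J_x)\to\bS_x$ compatible with $\lambda$.
\end{proposition}
\begin{proof}
Let $T$ be the Tate module of $J_{(0,\dots,0)}$, and let $\chi_i$ be the quadratic character attached to $q_{i,0}q_{i,1}$. The character $\prod\chi_i^{x_i}$ takes values in $R^\times$. Twist $T\otimes R$ by it to obtain a Galois module $\mathbf{T}$. Then $\mathbf{T}$ specializes at $x$ to the Tate module $T_x$ of $J_x$, and it reduces to $W$.

Let $\mathcal{G}$ be the Galois group over $\Q$ of the maximal pro-$2$ extension of $\Q(W)$ unramified outside $S$, $Q$, and the divisors of $\disc(f)$. It is topologically finitely generated. Choose a surjection $\tilde{\mathcal{G}}\to\mathcal{G}$ from a free profinite group of finite rank. The module $\mathbf{C}$ of continuous cocycles $\tilde{\mathcal{G}}\to\mathbf{T}$ is free of finite rank over $R$, and its formation commutes with specialization and reduction. We evaluate its elements on $\mathcal{G}$ by choosing lifts.

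Let $\sigma\in\mathcal{G}$ act on the roots of $f$ as an $n$-cycle. Then $\sigma-1$ is invertible on $W$ and on each $T_x$. So each class in $\cL$ or in $\fS(J_x)$ is represented by a unique cocycle on $\mathcal{G}$ that vanishes at $\sigma$. This gives embeddings $\cL\subset\mathbf{C}\otimes\F_2$ and $\fS(J_x)\subset\mathbf{C}_x$. Consider the following $R$-linear equations on $c\in\mathbf{C}$.
\begin{itemize}
\item We require that $c$ vanish at $\sigma$ and on the kernel of $\tilde{\mathcal{G}}\to\mathcal{G}$.
\item For $p\notin S$ dividing $\disc(f)$, we require that $c(\tau)\in(\tau-1)T\otimes R$.
\item For $v\in S$, choose topological generators $\sigma_1,\dots,\sigma_m$ of a decomposition group. The $\chi_i$ are trivial on this group. Let $M_v\subset T^m$ be the module of values of Kummer cocycles on the generators. We require that $(c(\sigma_j))_j\in M_v\otimes R$.
\end{itemize}
Each $M_v$ is a direct summand of $T^m$, because the quotient of $\HH^1(\Q_v,T)$ by the Kummer classes is the Tate module of $\HH^1(\Q_v,J_x)$, which is torsion-free. The reduction of $M_v$ consists of the values of the cocycles that represent the Kummer image in $\HH^1(\Q_v,W)$. Hence the reductions of our equations cut out exactly $\cL$. Their specializations at $x$ hold on $\fS(J_x)$.

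Select finitely many of these equations whose reductions form a basis of the annihilator of $\cL$. Let $\bL\subset\mathbf{C}$ be their common kernel. Since $R$ is local, $\bL$ is a free direct summand with reduction $\cL$, and $\bL_x$ contains $\fS(J_x)$.

Define $u_q$ and $t_q$ on $\bL$ by \eqref{eq-ut}. To define $\lambda$, extend the map $M_2\to\Z_2^g$ given by the logarithm to a linear map on $T^m$, and tensor with $R$. The primes of $Q$ that divide $d_x$ are those of $Y(x)$. So the local computations show that $b^{Y(x)}$ vanishes on $\fS(J_x)$.
\end{proof}

\subsection{The distribution of the reduction}

Let $P_1,\dots,P_N$ be disjoint finite sets of special primes outside $S$, each having a single image in $\Delta_S$. For each $i$ independently, choose distinct $q_{i,0},q_{i,1}\in P_i$ uniformly at random. The group $\Sel^\varnothing$ does not depend on this choice. We call $(P_i)$ \emph{$\gamma$-generic} if, for every $i$, we have $\#P_i\geq1/\gamma$ and $|\sum_{p\in P_i}\varepsilon_p(\delta)|\leq\gamma\,\#P_i$ for every nonzero $\delta$ that is unramified outside $S\cup Q$ for some choice of $Q$.

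\begin{proposition}\label{prop-random}
Let $N_0\leq N$, and let $Q_0$ consist of the first $N_0$ pairs of primes. Suppose that $(P_i)$ is $\gamma$-generic, with $\gamma$ sufficiently small in terms of $N$ and $g$. Then:
\begin{enumerate}
\item[$(a)$] The map $\Sel^\varnothing\to\bigoplus_{q\in Q_0}\HH^1(\Q_q,W)$ fails to be injective with probability at most $2\cdot4^{-N_0}\,\#\Sel^\varnothing$.
\item[$(b)$] Condition on a choice of $Q_0$ for which it is injective. The distribution of $(\cL,\lambda)$ is then at most $C(N_0)$ times the uniform distribution on marked Lagrangians, where $C(N_0)$ depends only on $N_0$ and $g$.
\end{enumerate}
\end{proposition}
\begin{proof}
Reveal the primes one at a time. Suppose that we are given at most $2N+g$ linearly independent classes, unramified outside $S$ and the primes revealed so far. For the next prime $q$, we have $(-1)^{t_q(\delta)}=\varepsilon_q(\delta)$ on their span. By genericity and Fourier inversion, their values under $t_q$ are jointly uniform up to an error $O_{N,g}(\gamma)$. Applying this to each nonzero element of $\Sel^\varnothing$ proves $(a)$.

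For $(b)$, the Lagrangian $\Sel^{Q_0}$ is transverse to some $Y\subset Q_0$. Then $\cL$ is also transverse to $Y$. Let $K$ be its matrix, and let $(c_q)_{q\in Q}$ be the basis dual to $b^Y$. Each $c_q$ depends only on $Q_0$ and $q$.

The Selmer group defined by our local conditions outside $Q_0$, and by $b^Y=0$ on $Q_0$, is self-dual and zero. By Poitou--Tate duality, there are classes $c'_1,\dots,c'_g$ that satisfy these conditions away from $2$, and whose Tate pairings with the Kummer image at $2$ are the coordinates $\lambda_1,\dots,\lambda_g$ of $\lambda$. They depend only on $Q_0$. The $\lambda_j$ are linearly independent, so the $c'_j$ and the $c_q$ are together linearly independent.

For $q\notin Q_0$ and any prime $q'$ revealed before $q$, we have
\[
K_{qq'}=t_q(c_{q'}),\qquad\lambda_j(c_q)=t_q(c'_j).
\]
The second identity is global reciprocity for $c_q$ and $c'_j$, in which only the places $2$ and $q$ contribute. By the first paragraph, the entries of $K$ and $\lambda$ that are not determined by $Q_0$ take any given values with at most twice the uniform probability. This proves $(b)$, with $C(N_0)=10\cdot2^{\binom{2N_0}{2}+2gN_0}$.
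\end{proof}

\section{Proof of Theorem~\ref{thm-null}}\label{sec-proof}

We need one more input. Bhargava and Gross proved that the average size of the $2$-Selmer group is $3$ in every family of odd-degree hyperelliptic curves of genus $g$ defined by finitely many congruence conditions; see \cite[Theorem 1.1]{BG13} and the sentences that follow it. They normalize $a_1=0$; see \cite{PS14} for the passage to $\cF_g$. We use only that the average over any congruence subfamily of $\cF_g$ is bounded in terms of $g$.

Call a pair $(f,d)$ \emph{bad} if the conclusion of Theorem~\ref{thm-null} fails for it. Let $\epsilon>0$. We show that bad pairs have proportion $O_g(\epsilon)$ when first $X$ and then $D$ tend to infinity.

\medskip
\noindent\emph{Step 1: choice of parameters.} Choose $\kappa$ so that $\cF_g^\kappa$ has lower density at least $1-\epsilon$, and choose $N_0$ with $4^{-N_0}\leq\epsilon$. Let $\eta$ be given by Proposition~\ref{prop-lag}, applied to $\epsilon/C(N_0)$.

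The set $\cF_g^\kappa$ lies in a compact open set $U\subset\cF_g(\Z_2)$. For fixed $d$, the map $(f,P)\mapsto(f,\log P)$ is a local isomorphism on the compact manifold of pairs with $f\in U$ and $P\in J_{f,d}(\Q_2)$. Its image is thus compact and open. So, up to scaling, only finitely many lattices $\log J_{f,d}(\Q_2)$ occur as $f\in U$ and $d$ vary. Fix a basis for each.

The part of $\cZ$ above $U$ is compact of measure zero, so it has compact open neighborhoods of arbitrarily small measure. Such a neighborhood has only finitely many distinct fibers. By Markov's inequality, we can discard a compact open set of $f$ of measure at most $\epsilon$, and find $k\geq2$, so that the following holds for all remaining $f$ and all $d$. In the chosen basis, the vectors of $\Z_2^g$ that are zero or project into the fiber $\cZ_f$ lie in a $\Z_2^\times$-stable union $Z$ of classes modulo $2^k$ of measure at most $\eta$. Here $Z$ depends only on $f$ and the class of $d$ in $\Q_2^\times/\Q_2^{\times2}$.

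Finally, choose $N\geq N_0$ large enough for Proposition~\ref{prop-lag}. All these parameters are now fixed, and $o(\cdot)$ refers to the limit $D\to\infty$.

\medskip
\noindent\emph{Step 2: dividing the twists into boxes.} Consider the intervals $[z,(1+1/N)z)$, where $z$ is a power of $1+1/N$ with
\[
\exp((\log D)^{1/2})\leq z\leq\exp((\log D)^{3/4}).
\]
Divide them into $N$ groups so that the sum of $1/p$ over the primes in each group tends to infinity. The events that the various primes $p$ are special are independent congruence conditions on $f$, with densities tending to $1/(2g)$. By Chebyshev's inequality, after discarding a set of $f$ of density $o(1)$, the sums over special primes also tend to infinity, uniformly in $f$.

For such an $f$, all but $o(D)$ of the integers $d\leq D$ have the following properties:
\begin{itemize}
\item $d$ has a special prime factor in each group;
\item $d$ has at most $2\log\log D$ distinct prime factors;
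\item $d$ has at most one prime factor, counted with multiplicity, in each interval.
\end{itemize}
The first two follow from the Tur\'an--Kubilius inequality. The third fails for $O(D\log\log D/(\log D)^{1/2})$ integers, since $\sum1/p\ll1/\log z$ on each interval.

Given such a $d$, let $q_i$ be its least special prime factor in the $i$-th group, and let $z_i$ be the left endpoint of the interval containing $q_i$. Put $d_0=d/(q_1\cdots q_N)$, and define $S$ and $\Delta_S$ as in \S\ref{sec-cube}. Let $P_i$ be the set of special primes in the interval of $q_i$ that have the same image as $q_i$ in $\Delta_S$. We call the set $d_0P_1\cdots P_N$ the \emph{box} of $d$. Every member of a box has the three properties above and gives rise to the same box. So distinct boxes are disjoint, and they lie in $[1,3D]$.

\medskip
\noindent\emph{Step 3: most boxes are generic.} We have $\#\Delta_S=4^{\#S}\ll(\log D)^3$. Fix $i$ and $z_i$. There are at most $D/z_i$ choices of $d/q_i$, and each determines $d_0$. For each of them, at most $\#\Delta_S\cdot z_i^{3/4}$ choices of $q_i$ lead to $\#P_i<z_i^{3/4}$. Summing over $i$ and $z_i$, we find that only $o(D)$ integers $d\leq D$ have such a box. We discard these boxes.

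Next, apply Proposition~\ref{prop-cheb} with $M=D^3$ and $r=z^{2/3}$, taking $P$ to be the set of all primes in an interval $[z,(1+1/N)z)$ that have a given image in $\Delta_S$, for a given $d_0\leq D$. These sets do not depend on $f$, and there are at most $D^2$ of them. The exceptional $f$ therefore have upper density at most
\[
D^{2+3c_1}\exp\Big(-c_2\exp\big(\tfrac13(\log D)^{1/2}\big)\Big)=o(1),
\]
and we discard them. The product of the primes in $S\cup Q$ is $O(D^2)$, so it is at most $M$. Since $\varepsilon_p=0$ when $p$ is not special, every remaining box is $\gamma$-generic with $\gamma=\max_i z_i^{-1/12}=o(1)$.

\medskip
\noindent\emph{Step 4: the bad twists in one box.} Fix a remaining $f$ and a remaining box. Choose $Q$ at random as in Proposition~\ref{prop-random}, and choose $x\in\{0,1\}^N$ uniformly. Then $d_x$ is uniformly distributed in the box.

Suppose that the map in Proposition~\ref{prop-random}$(a)$ is injective and that $(f,d_x)$ is bad. Proposition~\ref{prop-lift} gives a nonzero element of $\bS_x$ whose image under $\lambda$ is zero or projects into $\cZ_f$. Dividing it by a power of $2$, we see that $x$ hits $Z$. By Propositions~\ref{prop-random} and~\ref{prop-lag}, the proportion of bad twists in the box is at most
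\begin{equation}\label{eq-final}
2\cdot4^{-N_0}\,\#\Sel^\varnothing+C(N_0)\cdot\frac{\epsilon}{C(N_0)}\leq3\epsilon\,\#\Sel^\varnothing.
\end{equation}

\medskip
\noindent\emph{Step 5: averaging over $f$.} For fixed $D$, the collection of boxes depends only on the class of $f$ modulo the product of the primes up to $D$. Fix such a class and a box. By Dirichlet's theorem, there is a prime $m\notin S$ with the same image as $q_1\cdots q_N$ in $\Delta_S$. For $f\in\cF_g^\kappa$, the groups $\Sel^\varnothing$ and $\Sel_2J_{f,d_0m}$ have the same local conditions away from $m$. Hence
\[
\#\Sel^\varnothing\leq4^g\,\#\Sel_2J_{f,d_0m}.
\]
As $f$ runs over its residue class, the curves $C_{f,d_0m}$ run over a congruence subfamily of $\cF_g$, with heights multiplied by $d_0m$. By the theorem of Bhargava and Gross, the right-hand side has average $O_g(1)$ as $X\to\infty$.

Now sum \eqref{eq-final} over the finitely many residue classes and boxes, recalling that the boxes have total size at most $3D$. Adding the discarded pairs, we conclude that the proportion of bad pairs has limit superior $O_g(\epsilon)+o(1)$ as $X\to\infty$. Since $\epsilon$ was arbitrary, Theorem~\ref{thm-null} follows, and with it Theorems~\ref{thm-main} and~\ref{thm-rank}. \qed

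\end{document}
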